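\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\bn}{\bar n}
\DeclareMathOperator{\dv}{div}

\title[Half-horocycles of foliations]{Unique ergodicity and equidistribution of
half-horocycles for foliations by hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the horocycle flow of a minimal smooth foliation of a closed
$3$-manifold by hyperbolic surfaces is uniquely ergodic, unless the foliation
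is an affine suspension. For transversely conformal foliations of any
codimension without transverse invariant measure, the same exception is the
only one. In its absence, we classify the invariant measures of the horocycle
flow and determine the distribution of every half-horocycle.
\end{abstract}
\maketitle

\section{Introduction}

Furstenberg \cite{Fu} proved that the horocycle flow $(h^s)$ of a closed
hyperbolic surface has a single invariant probability measure. Every
half-horocycle $(h^sx)_{s\ge0}$ is therefore equidistributed, which refines the
minimality theorem of Hedlund \cite{He}.

Let now $\F$ be a foliation of a closed connected manifold $M$ by oriented
hyperbolic surfaces. Throughout, $\F$ is $C^\infty$, and the leaves carry the
Poincar\'e metric in the conformal class of a smooth Riemannian metric of $M$.
The geodesic and horocycle flows of the leaves form two continuous flows on the
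compact space $X=T^1\F$. Together they give an action of the affine group $B$.
The extension of Hedlund's theorem to this setting is studied in
\cite{MMV}, \cite{ADMV1} and \cite{Ma1}.

The question of extending Furstenberg's theorem is discussed by Alcalde Cuesta,
Dal'Bo, Mart\'inez and Verjovsky \cite{ADMV2}, who settle it for minimal
Riemannian foliations. The other main known case is that of flat projective
bundles over a closed surface. Bonatti and G\'omez-Mont \cite{BG} treated
projective lines, and Bonatti, Eskin and Wilkinson \cite{BEW} treated
irreducible bundles with simple top Lyapunov exponent. To our knowledge, the
question has remained open for foliations of $3$-manifolds.

Measures invariant under the whole group $B$ are better understood. They
correspond to harmonic measures \cite{BM}. If $\F$ is transversely conformal
and has no transverse invariant measure, each minimal set carries exactly one of
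them \cite{DK}, \cite{BGM}. But a horocycle-invariant measure need not be
invariant under $B$. For the weak unstable foliation of the suspension of a
hyperbolic automorphism of the $2$-torus, the horocycle flow has a circle of
invariant tori \cite{MMV}. The following definition describes this example.

\begin{defn}
A minimal set $\Lambda$ of $\F$ is an \emph{affine suspension} if there are
$\ell>0$ and a continuous map $\theta:\Lambda\to\R/\ell\Z$ that lifts to a
Busemann function on the universal cover of each leaf of $\Lambda$.
\end{defn}

We prove that in dimension three nothing else can happen.

\begin{thm}\label{three}
Let $\F$ be a minimal foliation by hyperbolic surfaces of a closed
$3$-manifold $M$. Its horocycle flow is uniquely ergodic if and only if $\F$ is
not an affine suspension. If $\F$ is an affine suspension, then $M$ fibres over
the circle with fibre a torus or a Klein bottle.
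\end{thm}

In particular, unique ergodicity always holds when $M$ is a hyperbolic
manifold.

The main case of Theorem \ref{three} follows from a result that needs neither
minimality nor codimension one. Call $\F$ \emph{contracting} if, for every
$B$-invariant probability measure, the holonomy along geodesics has negative top
Lyapunov exponent (Definition \ref{defcontr}). Transversely conformal foliations
without transverse invariant measure are contracting, by the work of Deroin and
Kleptsyn (Proposition \ref{conformal}).

Above each minimal set $\Lambda_i$ of $\F$ lies exactly one $B$-minimal set
$\M_i\subset X$ (Fact \ref{minimal}). Let $W_i$ be the set of vectors whose
forward geodesic orbit accumulates on a point of $\M_i$, and on no point of the
other sets $\M_j$.

\begin{thm}\label{main}
A contracting foliation by hyperbolic surfaces has finitely many minimal sets
$\Lambda_1,\dots,\Lambda_r$. If one of them is an affine suspension, the
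horocycle flow has infinitely many ergodic invariant probability measures.

Otherwise it has exactly $r$ of them, $m_1,\dots,m_r$. The measure $m_i$ is
$B$-invariant and has support $\M_i$. For every continuous function $f$ on $X$,
\begin{equation}\label{formula}
\frac1R\int_0^R f(h^sx)\,ds-\sum_{i=1}^r
\frac{\big|\{s\in[0,R]:h^sx\in W_i\}\big|}{R}\int f\,dm_i\longrightarrow0
\end{equation}
as $R\to+\infty$, uniformly in $x\in X$.
\end{thm}

In the conformal case, the finiteness of the number of minimal sets and the
basins of the geodesic flow were already described in \cite{DK} and
\cite{BGM}. What is new is the behaviour of the horocycle flow. By
\eqref{formula}, a half-horocycle is equidistributed exactly when each $W_i$ has
a density on it. Membership in $W_i$ depends only on the forward endpoint of a
vector. So this condition involves only one side of the centre of the horocycle
in the circle at infinity.

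Bonatti and G\'omez-Mont \cite{BG} also showed that large discs in the leaves of
their bundles become equidistributed. Matsumoto \cite{Ma2} found that this fails
for some other foliations. The next statement shows that, among the minimal
foliations covered by our two theorems, it can fail only for affine suspensions.

\begin{cor}\label{circles}
Suppose the horocycle flow is uniquely ergodic, as it is in Theorem \ref{three},
or in Theorem \ref{main} with $r=1$, when there is no affine suspension. Let $m$
be its invariant measure. Then the geodesic flow is mixing for $m$. Circles and
discs of radius $t$ in the universal covers of the leaves become equidistributed
in $M$ towards the projection of $m$ as $t\to\infty$, uniformly in their centre.
\end{cor}

A related work is the study of one-sided horocycles by Schapira \cite{Sch},
which builds on ideas of Coud\`ene. There, a half-horocycle is examined from deep
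inside its horoball, and the local product structure is used to glue neighbouring
orbits to the chosen half. Non-arithmeticity of the length spectrum then provides
motion in the direction of the geodesic flow. We use a similar gluing for
averages. It makes the averages on half-horocycles uniformly Lipschitz along the
leaves, with no hypothesis on $\F$. This bound absorbs the errors caused by the
variation of the Poincar\'e metric from leaf to leaf, so that no stable manifolds
have to be constructed. Affine suspensions play the role of an arithmetic length
spectrum.

Two ideas are borrowed from other works. Deducing unique ergodicity from equicontinuity of
horocycle averages is the method of Coud\`ene \cite{Co}, also used in
\cite{ADMV2}. Turning a negative exponent into a contraction of H\"older norms
goes back to Le Page \cite{LP}.

Section \ref{prelim} contains preliminaries, and affine suspensions are studied
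in section \ref{susp}. Theorem \ref{main} and Corollary \ref{circles} are proved
in section \ref{proofmain}, and Theorem \ref{three} in section \ref{dimthree}.

\section{Preliminaries}\label{prelim}

\subsection*{The Poincar\'e metric}

Let $\mathsf g_0$ be the given smooth metric on $M$, and write the Poincar\'e
metric of the leaves as $e^{2u}\mathsf g_0$. By Candel's theorem \cite{Ca1}, $u$
and all its leafwise derivatives are continuous on $M$. By a theorem of Dinh,
Nguy\^en and Sibony \cite[Theorem 2.1]{DNS}, valid for every transversally smooth
compact lamination by hyperbolic Riemann surfaces, $u$ is H\"older continuous.

We view $\pi:X\to M$ as the circle bundle of directions tangent to $\F$. Thus $X$
is a smooth closed manifold with a smooth foliation $\hat\F=\pi^{-1}\F$. Fix a
smooth Riemannian metric on $X$, with distance $d$. We write $\|\cdot\|$ for the
supremum norm of functions, and also for operator norms.

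\subsection*{Geodesic and horocycle flows}

Identifying a direction with a unit vector for the Poincar\'e metric gives a
continuous, locally free right action of $G=PSL(2,\R)$ on $X$. Its orbits are the
leaves of $\hat\F$. The stabilizer $\Gamma_x$ of $x$ is a copy of the fundamental
group of the leaf of $\pi(x)$. Put
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
\bn_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}.
$$
The geodesic flow is $x\mapsto xa_t$, the unstable horocycle flow is
$h^sx=xn_s$, and $B=\{n_sa_t\}$. We have
$$
n_sa_t=a_tn_{se^t},\qquad \bn_ra_t=a_t\bn_{re^{-t}}.
$$
The map $b\mapsto\pi(xb)$ from $B$ is a universal covering of the leaf of
$\pi(x)$, and $n_sa_t\mapsto t$ is a Busemann function on this cover. Each
$g\in G\setminus B$ can be written uniquely as
\begin{equation}\label{bruhat}
g=n_v\,\bn_1\,b,\qquad v\in\R,\ b\in B,
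\end{equation}
with $v$ and $b$ continuous in $g$. We write $|g|$ for the distance from $g$ to
the identity in a left-invariant Riemannian metric on $G$.

\subsection*{Local product structure}

Inside a leaf, the local product structure is given by a matrix identity. For
$1+rs>0$,
\begin{equation}\label{glue}
\bn_r\,n_s\,a_t=n_{s/(1+rs)}\,a_t\cdot a_{2\log(1+rs)}\,\bn_{re^{-t}/(1+rs)}.
\end{equation}
It glues the forward geodesics issued from the horocycle of $x\bn_r$ to those
issued from the horocycle of $x$, with the time shift $2\log(1+rs)$.

To compare different leaves, let $E_x$ be the orthogonal complement of $\hat\F$
at $x$. Let $\Sigma_x$ be the image under the exponential map of a ball of small
fixed radius in $E_x$. For $g\in G$, let $H(x,g):E_x\to E_{xg}$ be the derivative
of the holonomy along $(xg_\tau)$, where $(g_\tau)$ is a path from the identity
to $g$. The homotopy class of the projected path in the leaf of $\F$ depends only
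on $g$. Hence $H$ is well defined. It is continuous, and
$H(x,gg')=H(xg,g')H(x,g)$.

\begin{lem}\label{local}
There are $\beta\in(0,1]$ and $\varepsilon_0,C_0>0$ with the following
properties.
\begin{enumerate}
\item The maps $x\mapsto xg$ are $\beta$-H\"older, uniformly for $g$ in a compact
set.
\item If $d(x,y)\le\varepsilon_0$, then $y=y'g$ with $y'\in\Sigma_x$ and
$d(x,y'),|g|\le C_0\,d(x,y)$.
\item For $b\in G$ and $\eta>0$, there are $\delta,C>0$ such that, whenever
$y\in\Sigma_x$ and $d(x,y)\le\delta$, we have $yb=y'g$ with $y'\in\Sigma_{xb}$ and
$$
d(xb,y')\le\big(\|H(x,b)\|+\eta\big)\,d(x,y),\qquad |g|\le C\,d(x,y)^\beta .
$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a foliation chart of $\hat\F$, with leaf coordinate $z$ and transverse
coordinate $w$. The geodesic flow solves $\dot z=V(z,w)$, $\dot w=0$, where $V$
is a smooth expression in $z$, $w$, $u$ and the first leafwise derivatives of
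$u$. Since $u$ is H\"older and has bounded second leafwise derivatives, its first
leafwise derivatives are H\"older by interpolation. So $V$ is Lipschitz in $z$
and $\beta$-H\"older in $w$, for some $\beta>0$.

Changes of charts are smooth and preserve plaques. For two orbits starting at
distance $\rho$, the transverse coordinates therefore stay $O(\rho)$ apart during
a bounded time. By Gronwall's lemma, the leaf coordinates stay $O(\rho^\beta)$
apart. Finally, rotations act smoothly on $X$, and each element of $G$ is a
product of some $a_t$ and two rotations.

(2) The plaque through $y$ meets $\Sigma_x$ at a point $y'$, whose leafwise
distance to $y$ is $O(d(x,y))$. The vector fields generating the action of $G$
form a continuous frame of $T\hat\F$. So the maps $g\mapsto y'g$ are uniformly
bi-Lipschitz from a neighbourhood of the identity into the plaques.

(3) Apply (2) to $xb$ and $yb$. The bound on $|g|$ follows from (1). For small
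$\delta$, the path $(yb_\tau)$ stays close to $(xb_\tau)$, so $y'$ is the image
of $y$ under the holonomy from $\Sigma_x$ to $\Sigma_{xb}$. This holonomy has
derivative $H(x,b)$ at $x$, and its second derivatives are bounded uniformly in
$x$.
\end{proof}

\subsection*{Transverse contraction}

\begin{defn}\label{defcontr}
The foliation $\F$ is \emph{contracting} if every $B$-invariant probability
measure $m$ on $X$ satisfies
$$
\chi(m):=\lim_{t\to+\infty}\frac1t\int\log\|H(x,a_t)\|\,dm(x)<0 .
$$
\end{defn}

The limit exists by subadditivity, and it does not depend on the norms.

Suppose that $\F$ is transversely conformal, as is always the case in codimension
one. Choose a smooth metric on the normal bundle in the invariant conformal
class. The linear holonomy along a leafwise path $c$ is then a similarity ofratio $\exp\int_c\omega$, for a smooth leafwise closed $1$-form $\omega$. A finite
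measure on $M$ is \emph{harmonic} for a leafwise metric if it vanishes on
leafwise Laplacians. We use the following result.

\begin{thm}[Deroin--Kleptsyn \cite{DK}]\label{DKthm}
Let $\F$ be a transversely conformal foliation of a closed manifold, with no
transverse invariant measure. Then every ergodic harmonic probability measure
$\nu_0$ for $\mathsf g_0$ has negative Lyapunov exponent along leafwise Brownian
paths. Equivalently, by Candel's formula \cite{Ca2},
$\int\dv_{\mathsf g_0}\omega\,d\nu_0<0$.
\end{thm}

The consequence below is essentially in \cite{BGM}. We give the short deduction
because the Poincar\'e metric need not be transversely smooth.

\begin{prop}\label{conformal}
For any foliation by hyperbolic surfaces, the projection to $M$ of a
$B$-invariant measure is harmonic for the Poincar\'e metric. A transversely
conformal foliation without transverse invariant measure is contracting.
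\end{prop}

\begin{proof}
Let $m$ be a $B$-invariant probability measure and $\nu=\pi_*m$. Let $Z$ be a
vector field tangent to the leaves, continuous together with its leafwise
derivatives. Denote by $Z_1(x)$ and $Z_2(x)$ its components along the initial
velocities of $\pi(xa_t)$ and $\pi(xn_s)$. On a $B$-orbit, these two velocities
form an orthonormal frame of the hyperbolic plane, with divergences $1$ and $0$.
Hence $(\dv Z)\circ\pi=Z_1+\partial_tZ_1+\partial_sZ_2$, and
$$
\int\dv Z\,d\nu=\int Z_1\,dm .
$$
If $Z$ is the gradient of $\varphi$, then $Z_1=\partial_t(\varphi\circ\pi)$, so
the right side vanishes. Thus $\nu$ is harmonic.

If $Z$ is dual to $\omega$, the right side is $\chi(m)$. In dimension two, a
conformal change of metric by $e^{2u}$ multiplies the Laplacian and the
divergence of $1$-forms by $e^{-2u}$. So $\nu_0=e^{-2u}\nu$ is harmonic for
$\mathsf g_0$, and $\chi(m)=\int\dv_{\mathsf g_0}\omega\,d\nu_0$. This is negative
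by Theorem \ref{DKthm} and the ergodic decomposition of $\nu_0$.
\end{proof}

\section{Affine suspensions}\label{susp}

In this section $\F$ is any foliation by hyperbolic surfaces.

\subsection*{Minimal sets of the affine group}

Let $Y$ and $Y'$ be closed $B$-invariant subsets of $X$. Suppose that $x\in Y$
and $xg\in Y'$ for some $g\notin B$. By \eqref{bruhat}, there is $y\in Y$ with
$y\bn_1\in Y'$. By \eqref{glue}, for each $s>0$,
\begin{equation}\label{asymptotic}
d\big(y\bn_1n_sa_t,\ yn_{s/(1+s)}a_{t+2\log(1+s)}\big)\longrightarrow0
\qquad(t\to+\infty).
\end{equation}
The first point lies in $Y'$ and the second in $Y$. In particular, $Y$ and $Y'$
intersect. This gives the following known fact \cite{MMV}.

\begin{fact}\label{minimal}
The map $\pi$ induces a bijection between $B$-minimal sets of $X$ and minimal
sets of $\F$.
\end{fact}

\begin{proof}
If $\M$ is $B$-minimal, then $\pi(\M)$ is a closed union of leaves, so it contains
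a minimal set $\Lambda$. The set $\M\cap\pi^{-1}\Lambda$ is nonempty, closed and
$B$-invariant, so $\pi(\M)=\Lambda$. Conversely, every $\pi^{-1}\Lambda$ contains
a $B$-minimal set. Two such sets meet a common $G$-orbit. By the remark above
they intersect, hence coincide.
\end{proof}

\subsection*{Eigenfunctions}

An \emph{eigenfunction} on a $B$-minimal set $\M$ is a continuous function
$\varphi:\M\to\mathbb C$, not identically zero, such that
$$
\varphi(xn_sa_t)=e^{i\lambda t}\varphi(x)\qquad(x\in\M,\ s,t\in\R)
$$
for some real $\lambda\ne0$. Its modulus is constant, by minimality.

\begin{prop}\label{eigen}
A minimal set $\Lambda$ is an affine suspension if and only if the $B$-minimal
set $\M$ above it carries an eigenfunction. In that case $\pi:\M\to\Lambda$ is a
homeomorphism, all leaves of $\Lambda$ are planes or cylinders, and $\M$ carries
infinitely many ergodic probability measures for the horocycle flow.
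\end{prop}

\begin{proof}
Let $\varphi$ be an eigenfunction of modulus one. Suppose that $x$ and $xg$ both
lie in $\M$, with $g\notin B$. Apply \eqref{asymptotic} with $Y=Y'=\M$. Uniform
continuity of $\varphi$ gives
$$
\varphi(y\bn_1)=(1+s)^{2i\lambda}\varphi(y)\qquad\text{for all }s>0,
$$
which is impossible. So $x,xg\in\M$ forces $g\in B$.

No nontrivial rotation belongs to $B$. Hence $\pi$ is injective on $\M$, and it is
a homeomorphism onto $\Lambda$. Also $\Gamma_x\subset B$ for $x\in\M$. A discrete
subgroup of $B$ is trivial or cyclic, so the leaves are planes or cylinders.
Write $\varphi=e^{i\lambda\,\theta\circ\pi}$, with $\theta$ defined modulo
$2\pi/|\lambda|$. Then $\theta(\pi(xn_sa_t))=\theta(\pi x)+t$, so $\Lambda$ is an
affine suspension. The level sets of $\varphi$ are infinitely many disjoint
compact sets invariant under the horocycle flow, and each carries an ergodic
measure.

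Conversely, let $\theta:\Lambda\to\R/\ell\Z$ be as in the definition. Consider the
set of $x\in\pi^{-1}\Lambda$ such that $\theta(\pi(xa_t))=\theta(\pi x)+t$ for all
$t$. It is closed, and it consists of the leafwise gradient vectors of $\theta$.
It is therefore $B$-invariant, so it contains $\M$. The function
$\exp(2\pi i\,\theta\circ\pi/\ell)$ is an eigenfunction on $\M$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection*{Averages on half-horocycles}

For $f\in C(X)$ and $t\in\R$, put
$$
A_tf(x)=\int_0^1f(xn_sa_t)\,ds .
$$
The average of $f$ on a half-horocycle is such an average, seen from inside the
horoball:
\begin{equation}\label{back}
\frac1R\int_0^Rf(h^sx)\,ds=A_tf(xa_{-t}),\qquad R=e^t .
\end{equation}
To an interval $J=[s,s+|J|]$ we attach the element $b_J=n_sa_{-\log|J|}$ of $B$.
A change of variable shows that, for every partition of $[0,1]$ into finitely
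many intervals $J$,
\begin{equation}\label{cut}
A_tf(x)=\sum_J|J|\;A_{t+\log|J|}f(xb_J).
\end{equation}
In particular, let $b_{k,j}=n_{j/k}a_{\log k}$ and
$P_kF(x)=\frac1k\sum_{j=0}^{k-1}F(xb_{k,j})$, for an integer $k\ge1$. Then
\begin{equation}\label{markov}
A_{t+\log k}f=P_kA_tf .
\end{equation}
We measure regularity along the leaves by
$$
L(F)=\sup\big\{|F(xg)-F(x)|/|g|\ :\ x\in X,\ g\in G,\ |g|>0\big\}.
$$

\subsection*{Plan of the proof}

The main step is a compactness statement.

\begin{thm}\label{equicont}
Let $\F$ be contracting. There are $\alpha,C>0$ such that every $\beta$-H\"older
function $f$ with $L(f)<\infty$ satisfies
$$
\sup_{t\ge0}\|A_tf\|_{C^\alpha}<\infty,\qquad
\limsup_{t\to+\infty}\|A_tf\|_{C^\alpha}\le C\big(\|f\|+L(f)\big).
$$
For every $f\in C(X)$, the family $(A_tf)_{t\ge0}$ is relatively compact in
$C(X)$.
\end{thm}

The second bound gives the finiteness of the number of minimal sets. Compactness
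makes the limits of $t\mapsto A_tf$ almost periodic, and a nonzero frequency
produces an eigenfunction. This leads to the next result.

\begin{thm}\label{converge}
Let $\F$ be contracting, with no minimal set that is an affine suspension. Then,
for every $f\in C(X)$, the functions $A_tf$ converge uniformly as $t\to+\infty$.
\end{thm}

Theorem \ref{main} follows by identifying the limit and applying \eqref{back}.

\subsection*{Proof of Theorem \ref{equicont}}

We begin with the gluing along the leaves.

\begin{lem}\label{leafwise}
There is $C_1$ such that $L(A_tf)\le C_1(\|f\|+L(f))$ for all $f\in C(X)$ and all
$t\ge0$.
\end{lem}

\begin{proof}
Since $G$ is a length space, it suffices to consider $g$ near the identity. Such
a $g$ is a product $n_va_\tau\bn_r$ with $|v|+|\tau|+|r|=O(|g|)$. So we may assume
that $g$ is one of these three factors. For $s\in[0,1]$ we can then write
$$
g\,n_sa_t=n_{\sigma(s)}a_t\,g'(s).
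$$
For $g=n_v$, take $\sigma(s)=s+v$ and $g'$ trivial. For $g=a_\tau$, take
$\sigma(s)=se^{-\tau}$ and $g'=a_\tau$. For $g=\bn_r$, use \eqref{glue}. In each
case $\sigma$ is $O(|g|)$-close to the identity in $C^1$, and $|g'(s)|=O(|g|)$,
uniformly in $t\ge0$.

In the integral defining $A_tf(xg)$, removing $g'(s)$ costs $O(|g|)L(f)$. The
change of variable $\sigma$ then gives $A_tf(x)$, at the cost $O(|g|)\|f\|$.
\end{proof}

The next lemma is the only place where the contraction hypothesis is used.

\begin{lem}\label{moment}
There are an integer $k\ge2$ and numbers $\alpha\in(0,\beta^2]$, $\eta>0$ and
$\vartheta<1$ such that, for all $x\in X$,
$$
\frac1k\sum_{j=0}^{k-1}\big(\|H(x,b_{k,j})\|+\eta\big)^\alpha\le\vartheta .
$$
\end{lem}

\begin{proof}
Put $\psi_T(x)=\log\|H(x,a_T)\|$. Each $B$-invariant probability measure $m$
satisfies $\int\psi_T\,dm<0$ for some integer $T\ge1$. This condition is open in
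$m$, and by subadditivity it persists when $T$ is replaced by a multiple. The set
of $B$-invariant probability measures is compact. Hence there are $T$ and $c>0$
such that $\int\psi_T\,dm\le-2c$ for all of them.

Consider the probability measures
$\frac1t\int_0^t\int_0^1\delta_{xn_sa_\tau}\,ds\,d\tau$, where $x$ may vary with
$t$. Their limit points as $t\to\infty$ are invariant under the geodesic flow.
They are also invariant under the horocycle flow, because
$xn_sa_\tau n_v=xn_{s+ve^{-\tau}}a_\tau$. For large $t$, they therefore all give
$\psi_T$ an integral at most $-c$.

Cut $[0,t]$ into intervals of length $T$, and average over the position of the
first cut. Subadditivity gives
$\psi_t(y)\le\frac1T\int_0^t\psi_T(ya_\tau)\,d\tau+O(1)$. Thus
$$
\int_0^1\psi_t(xn_s)\,ds\le-\frac{ct}{T}+O(1)
$$
for large $t$, uniformly in $x$.

Take $t=\log k$. For $s\in[j/k,(j+1)/k]$ we have $n_sa_t=b_{k,j}n_{ks-j}$. By the
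cocycle relation, $\psi_t(xn_s)$ differs from $\log\|H(x,b_{k,j})\|$ by a quantity
bounded independently of $x$, $s$ and $k$. We can therefore fix $k$ such that
$$
\frac1k\sum_{j=0}^{k-1}\log\|H(x,b_{k,j})\|\le-1\qquad\text{for all }x .
$$
These logarithms are bounded, so
$\frac1k\sum_j\|H(x,b_{k,j})\|^\alpha\le1-\alpha+O(\alpha^2)$ uniformly in $x$.
Choose $\alpha$ small, and then $\eta$ small.
\end{proof}

Fix these constants. Let $\delta$ be given by Lemma \ref{local}(3) for $\eta$ and
the $k$ elements $b_{k,j}$. Define a transverse seminorm by
$$
[F]=\sup\big\{|F(y)-F(x)|/d(x,y)^\alpha\ :\ x\in X,\ y\in\Sigma_x,\
0<d(x,y)\le\delta\big\}.
$$
By Lemma \ref{local}(2),
\begin{equation}\label{holder}
\|F\|_{C^\alpha}\le C_2\big(\|F\|+L(F)+[F]\big).
\end{equation}

Let $y\in\Sigma_x$, with $\rho=d(x,y)\le\delta$. Write $yb_{k,j}=y_jg_j$ as in
Lemma \ref{local}(3), and put $\rho_j=d(xb_{k,j},y_j)$. Whether or not
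$\rho_j\le\delta$, we have
$$
|F(yb_{k,j})-F(xb_{k,j})|\le
\big([F]+2\delta^{-\alpha}\|F\|\big)\rho_j^\alpha+C\,L(F)\,\rho^\beta .
$$
Average over $j$. Lemma \ref{moment} gives
$\frac1k\sum_j\rho_j^\alpha\le\vartheta\rho^\alpha$, and so
$$
[P_kF]\le\vartheta\,[F]+C_3\big(\|F\|+L(F)\big).
$$
Apply this to $F=A_tf$. By \eqref{markov} and Lemma \ref{leafwise},
$$
[A_{t+\log k}f]\le\vartheta\,[A_tf]+C_4\big(\|f\|+L(f)\big)\qquad(t\ge0).
$$
For $0\le t\le\log k$, the numbers $[A_tf]$ are bounded, by Lemma \ref{local}(1)
and the inequality $\alpha\le\beta^2$. Iterating and using \eqref{holder} gives
the two bounds of the theorem. Relative compactness follows from Ascoli's theorem
when $f$ is smooth. It extends to $C(X)$ by density, since $\|A_tf\|\le\|f\|$.
\qed

\subsection*{Proof of Theorem \ref{converge}}

Let $\lambda\in\R$. Call a continuous function $\varphi:X\to\mathbb C$
\emph{$\lambda$-balanced} if, for all $x$ and all partitions of $[0,1]$ into
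finitely many intervals $J$,
$$
\varphi(x)=\sum_J|J|^{1+i\lambda}\,\varphi(xb_J).
$$
These functions satisfy a maximum principle.

\begin{lem}\label{maximum}
Let $\varphi$ be $\lambda$-balanced, and let $Y\subset X$ be nonempty, closed and
$B$-invariant. There is a $B$-minimal set $\M\subset Y$ on which
$|\varphi|=\max_Y|\varphi|$ and $\varphi(xn_sa_t)=e^{i\lambda t}\varphi(x)$ for
all $s,t$.
\end{lem}

\begin{proof}
Let $x\in Y$ maximize $|\varphi|$. The defining identity writes $\varphi(x)$ as a
convex combination of numbers whose modulus is no larger. They are therefore all
equal to $\varphi(x)$. Every subinterval of $[0,1]$ belongs to some partition, so
$$
\varphi(xn_sa_t)=e^{i\lambda t}\varphi(x)\qquad(t\ge0,\ 0\le s\le1-e^{-t}).
$$
Let $y=\lim xn_{1/2}a_{t_n}$, for some sequence $t_n\to+\infty$. For fixed $s$ and
$t$, we have
$xn_{1/2}a_{t_n}n_sa_t=xn_{1/2+se^{-t_n}}a_{t_n+t}$, and the last display applies
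to this point for large $n$. Hence $|\varphi(y)|=|\varphi(x)|$ and
$\varphi(yn_sa_t)=e^{i\lambda t}\varphi(y)$. Any $B$-minimal subset of
$\overline{yB}$ has the required properties.
\end{proof}

Put $F(t)=A_tf$. The map $F:\R\to C(X)$ is uniformly continuous, because $f$ is.
The operators $P_k$ have norm one, and the gaps between the numbers $\log k$ tend
to zero. So \eqref{markov} gives
\begin{equation}\label{nonexp}
\limsup_{\tau\to+\infty}\|F(t+\tau)-F(t'+\tau)\|\le\|F(t)-F(t')\| .
\end{equation}
By Theorem \ref{equicont} and Ascoli's theorem, there is a sequence
$t_n\to+\infty$ such that $F(t_n+\tau)$ converges to some $\Phi(\tau)$, locally
uniformly in $\tau\in\R$. By \eqref{nonexp},
$$
\sup_{\tau\in\R}\|\Phi(\tau+t)-\Phi(\tau+t')\|\le\|F(t)-F(t')\| .
$$
Hence the translates of $\Phi$ by $t\ge0$ form a totally bounded set for the
uniform norm. The same holds for all translates, since a finite family of them
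can be moved isometrically to positive parameters. By Bochner's criterion,
$\Phi$ is almost periodic.

Its Bohr coefficients
$$
\varphi_\lambda=\lim_{T\to\infty}\frac1T\int_0^Te^{-i\lambda\tau}\Phi(\tau)\,d\tau
$$
belong to $C(X)$. The identity \eqref{cut} passes from $F$ to $\Phi$, and shows
that $\varphi_\lambda$ is $\lambda$-balanced. Suppose that $\lambda\ne0$ and
$\varphi_\lambda\ne0$. Lemma \ref{maximum}, with $Y=X$, then gives an
eigenfunction on a $B$-minimal set. By Proposition \ref{eigen}, this contradicts
our assumption.

An almost periodic function is determined by its Bohr coefficients. So
$\Phi(\tau)=\varphi_0$ for all $\tau$. Since $P_k\varphi_0=\varphi_0$ for all $k$,
the argument for \eqref{nonexp} gives
$$
\limsup_{t\to+\infty}\|F(t)-\varphi_0\|\le\|F(t_n)-\varphi_0\| ,
$$
and the right side tends to $0$ with $1/n$. \qed

\subsection*{Proof of Theorem \ref{main}}

\emph{Finiteness.} Fix a smooth, compactly supported probability density $\kappa$
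on $G$. Let $\Lambda\ne\Lambda'$ be minimal sets. Choose a smooth function
$f_0:X\to[0,1]$ equal to $0$ on $\pi^{-1}\Lambda$ and to $1$ on
$\pi^{-1}\Lambda'$, and put
$$
f(x)=\int_Gf_0(xg)\,\kappa(g)\,dg .
$$
Then $f$ is $\beta$-H\"older, $\|f\|\le1$, and $L(f)$ is bounded in terms of
$\kappa$ alone. Each $A_tf$ equals $0$ on $\pi^{-1}\Lambda$ and $1$ on
$\pi^{-1}\Lambda'$. By the second bound of Theorem \ref{equicont}, the distance
between these two sets is bounded below independently of $\Lambda$ and
$\Lambda'$. So there are finitely many minimal sets.

If one of them is an affine suspension, Proposition \ref{eigen} gives infinitely
many ergodic measures. Assume from now on that none is.

\emph{Invariant measures.} Let $\Pi f=\lim A_tf$, given by Theorem
\ref{converge}. This function is $0$-balanced, by \eqref{cut}. Lemma
\ref{maximum}, with $Y=\M_i$, shows that it is constant on $\M_i$. Its value there
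is a positive linear functional of $f|_{\M_i}$, so it equals $\int f\,dm_i$ for a
probability measure $m_i$ on $\M_i$.

Composing $f$ with $a_\tau$ replaces $A_tf$ by $A_{t+\tau}f$. Composing $f$ with
$n_v$ changes $A_tf$ by $O(e^{-t})$. Hence $m_i$ is $B$-invariant, and its support
is $\M_i$ by minimality.

Choose continuous functions $f_i:X\to[0,1]$ with $f_i=\delta_{ij}$ on $\M_j$, and
put $p_i=\Pi f_i$. By Lemma \ref{maximum}, a $0$-balanced function that vanishes
on every $\M_j$ vanishes everywhere. Hence $\sum_ip_i=1$ and
$\Pi f=\sum_ip_i\int f\,dm_i$. With \eqref{back}, this gives
\begin{equation}\label{almost}
\frac1R\int_0^Rf(h^sx)\,ds-\sum_ip_i(xa_{-\log R})\int f\,dm_i\longrightarrow0,
\end{equation}
uniformly in $x$. Integrate \eqref{almost} against a probability measure
invariant under the horocycle flow. It follows that this measure is a convex
combination of the $m_i$. These have disjoint supports, so they are exactly the
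ergodic measures.

\emph{Identification of the weights.} The sets $W_i$ are invariant under the
geodesic flow. So \eqref{formula} follows from \eqref{almost} once we know that
\begin{equation}\label{weights}
p_i(x)=\big|\{s\in[0,1]:xn_s\in W_i\}\big| .
\end{equation}
Fix $x$. Since $p_i$ is $0$-balanced, the function $J\mapsto|J|\,p_i(xb_J)$ is
additive on intervals of $\R$. It lies between $0$ and $|J|$. It is therefore
equal to $\int_Jw_i$, for a measurable function $w_i:\R\to[0,1]$.

Let $s$ be a Lebesgue point of all the $w_i$, and let $y$ be an accumulation point
of $xn_sa_t$ as $t\to+\infty$. For fixed $b\in B$, we have $n_sa_tb=b_J$ for an
interval $J$ whose length is comparable to $e^{-t}$ and which lies within
$O(e^{-t})$ of $s$. Hence $p_i(yb)=w_i(s)$ for all $b\in B$ and all $i$. The set
$\overline{yB}$ contains some $\M_j$, so $w_i(s)=\delta_{ij}$. Thus $j=j(s)$ does
not depend on $y$, and $y\notin\M_i$ for $i\ne j$.

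It remains to show that, for almost every such $s$, the orbit $(xn_sa_t)$ does
accumulate on $\M_{j(s)}$. If not, there are $j$, $T$, $\varepsilon>0$ and a set
$S$ of positive measure of such points $s$, with $j(s)=j$ and
$d(xn_sa_t,\M_j)\ge\varepsilon$ for all $t\ge T$. Let $s\in S$ be a density point
of $S$, and let $y=\lim xn_sa_{t_n}$ with $t_n\to+\infty$. Given $v,\tau\in\R$,
choose $s_n\in S$ with $(s_n-s)e^{t_n}\to v$. Then
$xn_{s_n}a_{t_n+\tau}\to yn_va_\tau$. So the whole orbit $yB$ stays at distance at
least $\varepsilon$ from $\M_j$, although its closure contains $\M_j$. This
contradiction shows that $w_i(s)=\mathbf 1_{W_i}(xn_s)$ almost everywhere, which
is \eqref{weights}. \qed

\subsection*{Proof of Corollary \ref{circles}}

The geodesic flow normalizes the horocycle flow, so it preserves $m$. By unique
ergodicity, for each $\eta>0$ and $f\in C(X)$,
\begin{equation}\label{short}
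\frac1\eta\int_0^\eta f(xn_sa_t)\,ds\longrightarrow\int f\,dm\qquad(t\to+\infty),
\end{equation}
uniformly in $x$. For $f'\in C(X)$, invariance of $m$ gives
$$
\int f'(x)f(xa_t)\,dm=\int\frac1\eta\int_0^\eta f'(xn_s)f(xn_sa_t)\,ds\,dm .
$$
Replacing $f'(xn_s)$ by $f'(x)$ makes an error that tends to $0$ with $\eta$,
uniformly in $t$. Then \eqref{short} gives mixing.

For the rotation
$k_\phi=\left(\begin{smallmatrix}\cos\phi&-\sin\phi\\
\sin\phi&\cos\phi\end{smallmatrix}\right)$, with $\phi$ small, we have
$$
k_\phi a_t=n_{\tan\phi}\,a_t\cdot a_{2\log\cos\phi}\,\bn_{-e^{-t}\tan\phi}.
$$
So the mean of $f(xk_\phi a_t)$ over $0\le\phi\le\eta$ differs from the left side
of \eqref{short} by an amount that tends to $0$ with $\eta$, uniformly in $x$ and
$t\ge0$. Cutting a circle into such arcs proves the assertion for circles. The
assertion for discs follows by integrating over the radius. \qed

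\section{Foliations of $3$-manifolds}\label{dimthree}

In this section $M$ has dimension three.

\subsection*{Affine suspensions in codimension one}

\begin{lem}\label{bundle}
If a minimal set $\Lambda$ is an affine suspension, then $\Lambda=M$, and $M$
fibres over the circle with fibre a torus or a Klein bottle.
\end{lem}

\begin{proof}
The leaves of $\Lambda$ are planes or cylinders, by Proposition \ref{eigen}. So
$\Lambda$ is not a compact leaf. By Duminy's theorem \cite{CC}, an exceptional
minimal set of a transversely oriented $C^2$ foliation of codimension one on a
closed manifold contains a leaf with a Cantor set of ends. Passing to a double
cover if necessary, we see that $\Lambda$ is not exceptional. Hence $\Lambda=M$.

Transport the action of $B$ from $\M$ to $M$ by $\pi$. Since
$\theta(pa_t)=\theta(p)+t$, the manifold $M$ is the mapping torus of the map
$a_\ell$ on $S=\theta^{-1}(0)$. Let $I$ be a short transverse arc through a point
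of $S$. The map $(w,s,t)\mapsto wn_sa_t$, for $w\in I$ and small $s,t$, is a
topological chart of $M$. In this chart, $S$ is the graph $t=-\theta(w)$.

So $S$ is a closed surface. It carries the flow $(n_s)$, which has no fixed
point. By the Lefschetz theorem, each component of $S$ has Euler characteristic
zero. As $M$ is connected, it is the mapping torus of the first return map to one
component.
\end{proof}

Suppose, then, that $M$ is not such a bundle and that $\F$ has no transverse
invariant measure. The ergodic measures of the horocycle flow are in bijection
with the minimal sets of $\F$, and \eqref{formula} holds with no further
assumption.

\subsection*{Foliations with a transverse invariant measure}

This case is close to the Riemannian one \cite{ADMV2}. The invariant measure need
not be smooth, so we give a direct proof. It uses loops in the leaves, in the
manner of \cite{Sa} and \cite{ADMV1}.

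\begin{lem}\label{loops}
Suppose there is a compact set $K\subset G\setminus B$ that meets $\Gamma_x$ for
every $x\in X$. Then every probability measure invariant under the horocycle flow
is $B$-invariant.
\end{lem}

\begin{proof}
Let $\mu$ be ergodic for the horocycle flow. By Birkhoff's theorem in both time
directions, there is a point $x$ such that, for all real $c<c'$, the arcs
$\{xn_s:cR\le s\le c'R\}$ become equidistributed towards $\mu$ as $R\to+\infty$.

The point $y_t=xa_{-t}$ is fixed by an element of $K$. By \eqref{bruhat},
$$
y_t\,n_{v_t}\bn_1=y_t\,n_{v'_t}a_{\tau_t},
$$
with $v_t,v'_t,\tau_t$ bounded. Pass to a sequence $t\to+\infty$ along which they
converge, and let $\tau=\lim\tau_t$. Multiply on the right by $n_sa_t$, where
$s>0$. By \eqref{glue},
$$
x\,n_{e^t(v_t+s/(1+s))}\,a_{2\log(1+s)}\,\bn_{e^{-t}/(1+s)}
=x\,n_{e^t(v'_t+se^{-\tau_t})}\,a_{\tau_t}.
$$
Apply $f\in C(X)$ to both sides, and average over $s\in[s_0,s_0+\eta]$. Letting
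first $t\to+\infty$ and then $\eta\to0$, we obtain
$$
\int f(ya_{2\log(1+s_0)})\,d\mu(y)=\int f(ya_\tau)\,d\mu(y)
\qquad\text{for all }s_0>0 .
$$
So the image of $\mu$ under $a_t$ does not depend on $t>0$, and $\mu$ is invariant
under the geodesic flow. The ergodic decomposition gives the general case.
\end{proof}

\subsection*{Proof of Theorem \ref{three}}

Proposition \ref{eigen} and Lemma \ref{bundle} prove the assertions about affine
suspensions. If $\F$ has no transverse invariant measure, it is contracting by
Proposition \ref{conformal}, and Theorem \ref{main} applies with $r=1$. It remains
to prove unique ergodicity when $\F$ has a transverse invariant measure.

By minimality, this measure has full support and no atom. It defines a length on
transversals, for which all holonomy maps are isometries. In particular, holonomy
groups have order at most two. By compactness, there is $\varepsilon>0$ such that
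the holonomy along any path is defined on the transverse interval of radius
$\varepsilon$. Leaves are dense, so any other invariant measure gives the same
mass to all short intervals of equal length. The transverse invariant measure is
thus unique up to a constant.

By Plante's theorem \cite{Pl}, in codimension one the leaves in the support of a
transverse invariant measure have polynomial growth. The hyperbolic plane and its
cyclic quotients grow exponentially, so every $\Gamma_x$ is nonelementary. Its
subgroup of elements with trivial holonomy has index at most two, and therefore
contains some $g\notin B$.

Since $g$ has trivial holonomy, $yg$ lies in the plaque of $y$, close to $y$, for
every $y$ near $x$. So $\Gamma_y$ contains an element near $g$. Covering $X$ by
finitely many such neighbourhoods gives the hypothesis of Lemma \ref{loops}.

Hence a probability measure $m$ invariant under the horocycle flow is
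$B$-invariant, and $\pi_*m$ is harmonic. By a theorem of Kaimanovich \cite{Ka},
when all leaves have subexponential growth, a harmonic measure is locally the
product of the area of the leaves and a transverse invariant measure. So $\pi_*m$
is uniquely determined. By Bakhtin and Mart\'inez \cite{BM}, the projection
$\pi_*$ is a bijection from $B$-invariant measures to harmonic measures. So $m$ is
unique. \qed

\medskip
Our arguments give no rate of equidistribution. They also use compactness in an
essential way, so the following case is left open.

\begin{question}
Let $\F$ be a holomorphic foliation of the complex projective plane with
hyperbolic singularities and no invariant algebraic curve. Does its horocycle
flow have only one ergodic invariant probability measure, apart from those
carried by closed horocycles?
\end{question}

\begin{thebibliography}{ADMV2}

\bibitem[ADMV1]{ADMV1} F. Alcalde Cuesta, F. Dal'Bo, M. Mart\'inez, A. Verjovsky,
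\emph{Minimality of the horocycle flow on laminations by hyperbolic surfaces with
non-trivial topology}, Discrete Contin. Dyn. Syst. 36 (2016), 4619--4635.

\bibitem[ADMV2]{ADMV2} F. Alcalde Cuesta, F. Dal'Bo, M. Mart\'inez, A. Verjovsky,
\emph{Unique ergodicity of the horocycle flow on Riemannian foliations}, Ergodic
Theory Dynam. Systems 40 (2020), 1459--1479.

\bibitem[BM]{BM} Y. Bakhtin, M. Mart\'inez, \emph{A characterization of harmonic
measures on laminations by hyperbolic Riemann surfaces}, Ann. Inst. H. Poincar\'e
Probab. Stat. 44 (2008), 1078--1089.

\bibitem[BEW]{BEW} C. Bonatti, A. Eskin, A. Wilkinson, \emph{Projective cocycles
over $SL(2,\R)$ actions: measures invariant under the upper triangular group},
Ast\'erisque 415 (2020), 157--180.

\bibitem[BG]{BG} C. Bonatti, X. G\'omez-Mont, \emph{Sur le comportement
statistique des feuilles de certains feuilletages holomorphes}, Monogr. Enseign.
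Math. 38 (2001), 15--41.

\bibitem[BGM]{BGM} C. Bonatti, X. G\'omez-Mont, M. Mart\'inez, \emph{Foliated
hyperbolicity and foliations with hyperbolic leaves}, Ergodic Theory Dynam.
Systems 40 (2020), 881--903.

\bibitem[Ca1]{Ca1} A. Candel, \emph{Uniformization of surface laminations}, Ann.
Sci. \'Ecole Norm. Sup. 26 (1993), 489--516.

\bibitem[Ca2]{Ca2} A. Candel, \emph{The harmonic measures of Lucy Garnett}, Adv.
Math. 176 (2003), 187--247.

\bibitem[CC]{CC} J. Cantwell, L. Conlon, \emph{Endsets of exceptional leaves; a
theorem of G.~Duminy}, in Foliations: Geometry and Dynamics (Warsaw, 2000), World
Scientific, 2002, 225--261.

\bibitem[Co]{Co} Y. Coud\`ene, \emph{A short proof of the unique ergodicity of
horocyclic flows}, Contemp. Math. 485 (2009), 85--89.

\bibitem[DK]{DK} B. Deroin, V. Kleptsyn, \emph{Random conformal dynamical
systems}, Geom. Funct. Anal. 17 (2007), 1043--1105.

\bibitem[DNS]{DNS} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, \emph{Entropy for
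hyperbolic Riemann surface laminations I}, in Frontiers in Complex Dynamics,
Princeton Univ. Press, 2014, 569--592.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{The unique ergodicity of the horocycle
flow}, Lecture Notes in Math. 318, Springer, 1973, 95--115.

\bibitem[He]{He} G. A. Hedlund, \emph{Fuchsian groups and transitive horocycles},
Duke Math. J. 2 (1936), 530--542.

\bibitem[Ka]{Ka} V. A. Kaimanovich, \emph{Brownian motion on foliations: entropy,
invariant measures, mixing}, Funct. Anal. Appl. 22 (1988), 326--328.

\bibitem[LP]{LP} \'E. Le Page, \emph{Th\'eor\`emes limites pour les produits de
matrices al\'eatoires}, Lecture Notes in Math. 928, Springer, 1982, 258--303.

\bibitem[MMV]{MMV} M. Mart\'inez, S. Matsumoto, A. Verjovsky, \emph{Horocycle
flows for laminations by hyperbolic Riemann surfaces and Hedlund's theorem},
J. Mod. Dyn. 10 (2016), 113--134.

\bibitem[Ma1]{Ma1} S. Matsumoto, \emph{Remarks on the horocycle flows for
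foliations by hyperbolic surfaces}, Proc. Amer. Math. Soc. 145 (2017), 355--362.

\bibitem[Ma2]{Ma2} S. Matsumoto, \emph{Weak form of equidistribution theorem for
harmonic measures of foliations by hyperbolic surfaces}, Proc. Amer. Math. Soc.
144 (2016), 1289--1297.

\bibitem[Pl]{Pl} J. F. Plante, \emph{Foliations with measure preserving
holonomy}, Ann. of Math. 102 (1975), 327--361.

\bibitem[Sa]{Sa} O. Sarig, \emph{The horocycle flow and the Laplacian on
hyperbolic surfaces of infinite genus}, Geom. Funct. Anal. 19 (2010), 1757--1812.

\bibitem[Sch]{Sch} B. Schapira, \emph{Density and equidistribution of one-sided
horocycles of a geometrically finite hyperbolic surface}, arXiv preprint, 2009.

\end{thebibliography}

\end{document}
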